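\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage[colorlinks,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\usepackage{thmtools,thm-restate}
\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\calib}{cal}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\Var}{Var}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
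\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cX}{\mathcal{X}}

\title{Efficient Testing from Samples Implies Efficient Learning}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Can a class of Boolean functions be easy to test from random examples and yet hard to learn from them? We show that it cannot, unless the class is too large for any algorithm to learn. Every $m$-sample tester with proximity $\eps$ for a class of $2^{o(2^n)}$ functions on $n$ bits can be converted, as a black box and with polynomial overhead in time, into a PAC learner with error $\eps+\eta+o(1)$ that uses $O(m^2)+\poly(1/\eta)$ examples. The exponent $2$ is optimal. This is a converse to the observation of Goldreich, Goldwasser, and Ron that proper learning implies testing. For a class of any size, the same algorithm predicts labels down to the entropy rate of the class, which is the information-theoretic limit. With polynomially more examples, it can be made differentially private.

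We then characterize the properties that are testable from samples in \emph{polynomial time}, a question that Dwork and Tankala (2025) answered for a constant number of samples. A sparse property is efficiently testable from samples if and only if it is efficiently learnable and efficiently testable with queries. For an arbitrary property, learnability is replaced by \emph{regular-reducibility}, with respect to a notion of regularity that a single universal algorithm can attain in polynomial time.
\end{abstract}

\tableofcontents

\section{Introduction}

A sample-based tester sees pairs $(x,f(x))$, with $x$ uniform in $\{0,1\}^n$, and decides whether $f$ belongs to a class $\cP$ or is far from all of its members. A PAC learner sees the same pairs, is promised that $f\in\cP$, and must output an approximation to $f$. The tester produces one bit and the learner produces a whole function, so one expects testing to be easier. Goldreich, Goldwasser, and Ron \cite{GGR} observed that a proper learner yields a tester, and they began the search for testers that do better.

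We show that, with random examples, a tester cannot do much better in either samples or time. Every tester contains a learner, and the learner can be extracted by running the tester as a black box. This leads to a characterization of polynomial-time testability from samples.

\subsection{Background}

With membership queries, testing can be exponentially easier than learning. The functions that depend only on their first $n/2$ variables are tested by rerandomizing the other variables a few times, whereas learning them requires $\Omega(2^{n/2})$ labels. With random examples, the familiar separations are of two kinds. Some come from sheer size: the class of all functions is trivial to test and impossible to learn. Others are quadratic: unions of $d$ intervals, and halfspaces in $d$ Gaussian dimensions, can be tested from roughly $\sqrt d$ examples \cite{KR,BBBY}. We know of no earlier result that limits how much \emph{time} a tester can save, for general classes under a fixed distribution.

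A separate line of work asks what sample-testable properties look like. Blais and Yoshida \cite{BY} showed that a constant number of samples suffices exactly when the property essentially depends on the averages of $f$ over a fixed partition of constant size. Dwork and Tankala added computational efficiency. Below, $\cP_\eps$ is the set of functions within distance $\eps$ of $\cP$.

\begin{theorem}[\cite{DT}]\label{thm:DT}
Suppose a circuit of size $s$ tests $\cP$ with proximity $\eps$ from $m$ samples. Then $\cP\subseteq\cQ\subseteq\cP_\eps$, where membership of $f$ in $\cQ$ depends only on the averages of $f$ over a fixed partition with $2^{2^{O(m)}}$ parts, computed by a circuit of size $2^{O(m)}s$.
\end{theorem}

Together with its converse, this characterizes efficient testability when $m$ is constant. For polynomial $m$ it is vacuous. In that regime, \cite{DT} show that each member of $\cP$ has a small \emph{template}, a circuit that imitates it well enough to fool the tester. Their argument does not find the template, and their converse does not preserve running time. So the polynomial-time case of their question remained open.

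\subsection{Results Overview}

Our main theorem finds the structure behind a tester. To state it, let $\cB(h)$ denote the random Boolean function whose values are independent bits with means $h(x)\in[0,1]$. Let $\dist(h,\cC)$ be the expected distance of this function from a class $\cC$, and let $H_2$ be the binary entropy function.

\begin{restatable}{theorem}{thmmain}\label{thm:main}
Let $T$ be an $m$-sample test that rejects every function $\eps$-far from $\cC$ with probability at least $2/3$. Let $f$ be any function that $T$ accepts with probability at least $2/3$. There is an algorithm that, given $\eta\in(0,1)$, draws $O(m^2+\eta^{-5})$ examples of $f$ and makes $\poly(m,n,1/\eta)$ steps and black-box calls to $T$. It outputs a Boolean function $b$ and a partition $\pi$ of $\{0,1\}^n$ into $O(1/\eta)$ parts, each evaluated in polynomial time with $O(m^2)$ calls to $T$. Put $\delta=\eps+\eta+2^{-n/2}$. With probability at least $9/10$:
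\begin{enumerate}[(a)]
\item \textbf{(learning)} $\Pr_x[b(x)\ne f(x)]\le \eps+\eta+\sqrt{(2+\ln|\cC|)/2^n}$.
\item \textbf{(symmetry)} If $\bar f$ is obtained by averaging $f$ on each part of $\pi$, then $\dist(\bar f,\cC)\le\delta$.
\item \textbf{(entropy)} If $\delta\le1/2$, then $H\bigl(f(x)\mid\pi(x)\bigr)\le 2^{-n}\log_2|\cC|+H_2(\delta)$.
\end{enumerate}
\end{restatable}

The algorithm does not need to know $\cC$ or $\eps$. Taking $\cC=\cP$, part (a) turns a tester for $\cP$ into a learner with essentially the same $\eps$ whenever $\log|\cP|=o(2^n)$. This covers DNF formulas, decision trees, and circuits of polynomial size, as well as monotone functions. The class $\cC$ may also be much larger than $\cP$. For instance, it suffices that the tester reject the functions that are far from all circuits of size $2^{n/2}$. If the tester is tolerant, then the learner succeeds on every function that the tester tolerates.

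Parts (b) and (c) apply to classes of any size. Part (b) says that $f$ can be rerandomized inside each part without moving far from the class. Compared with Theorem~\ref{thm:DT}, the number of parts no longer depends on $m$, the classifier has polynomial size, and the partition is found efficiently. In exchange, it depends on $f$, and the invariance holds on average. Both the sample bound and the entropy bound are tight.

\begin{restatable}{proposition}{propopt}\label{prop:opt}
\begin{enumerate}[(i)]
\item For every power of two $d\le2^{n/2}$, some class of $2^d$ functions is testable with proximity $1/10$ from $O(\sqrt d)$ examples, but requires $\Omega(d)$ examples to learn with error $1/5$.
\item Let $f$ be uniform in a class $\cC$. If any algorithm computes a $k$-part partition $\pi$ from $N$ examples of $f$, then $\E H(f(x)\mid\pi(x))\ge2^{-n}\bigl(\log_2|\cC|-N-k(n+1)\bigr)$.
\end{enumerate}
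\end{restatable}

\subsubsection{Characterizing Efficient Testability}

From now on a property is a sequence $\cP=(\cP_n)$, and ``efficient'' means time $\poly(n/\eps)$. Our first equivalence is between learning and the relaxed testing of Kearns and Ron \cite{KR}, in which the tester must reject only those functions that are far from a larger class. It holds for a single distribution just as well as for all distributions.

\begin{restatable}{theorem}{thmrelaxed}\label{thm:relaxed}
Fix any family of example distributions. A class $\cP$ is efficiently PAC learnable under this family if and only if, for some polynomial $q$, an efficient sample-based tester accepts every $f\in\cP$ and rejects every $f$ that is $\eps$-far from all circuits of size $q(n/\eps)$.
\end{restatable}

We return to the uniform distribution and to testing in the usual sense. Call $\cP$ \emph{sparse} if $\log|\cP_n|=O(2^{cn})$ for some constant $c<1$. Call it \emph{efficiently query-testable} if an efficient algorithm with query access to $f$ distinguishes $\dist(f,\cP)>\eps$ from $\dist(f,\cP)\le1/q(n/\eps)$, for some polynomial $q$. This slight tolerance is automatic when each query is individually uniform.

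\begin{restatable}{theorem}{thmsparse}\label{thm:sparse}
A sparse property is efficiently testable from samples if and only if it is efficiently PAC learnable and efficiently query-testable.
\end{restatable}

Neither condition implies the other. The functions of the first $n/2$ variables are query-testable but not learnable. The parities whose coefficient vectors lie in a fixed undecidable set are learnable but not query-testable.

For properties that are not sparse, we need the part of $f$ that can be learned. Informally, $h$ is a regular template for $f$ if no efficient learner can find any pattern in the residual $f-h$.

\begin{definition}[Regular Template]\label{def:regular}
A \emph{$t$-auditor} is a randomized program of length at most $\log_2t$, run for at most $t$ steps on a fixed universal machine. On separate tapes it receives $n$, a list of $t$ examples labeled by $f$, a list of $t$ examples with labels drawn according to $h$, and a fresh uniform point $x$. It outputs $A(x)\in\{-1,0,1\}$, with $0$ as the default. We call $h:\{0,1\}^n\to[0,1]$ a \emph{$t$-regular template for $f$} if $\bigl|\E[A(x)(f(x)-h(x))]\bigr|\le1/t$ for every $t$-auditor.
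\end{definition}

\begin{definition}[Regular-Reducible]\label{def:reducible}
A property $\cP$ is \emph{polynomially regular-reducible} if the following holds for some polynomial $q$, all $n$, all $\eps\le1/2$, and all $t\ge q(n/\eps)$. Whenever $h$ is a $t$-regular template for $f$ and one of $\dist(f,\cP)$ and $\dist(h,\cP)$ is at most $1/q(n/\eps)$, both are at most $\eps$.
\end{definition}

\begin{restatable}{theorem}{thmgeneral}\label{thm:general}
A property is efficiently testable from samples if and only if it is polynomially regular-reducible and efficiently query-testable.
\end{restatable}

This is a polynomial-time counterpart, for functions, of the characterization of testable graph properties in \cite{AFNS}. Its proof gives every efficient tester a canonical form. First learn a regular template, by an algorithm that depends on $\cP$ only through $t$. Then decide without looking at $f$ again. The characterization is not purely combinatorial, since query-testability is a computational condition. The example of parities shows that some such condition is unavoidable.

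\subsubsection{Private Learning}

The hypothesis of Theorem~\ref{thm:main} has raw examples wired into it, so it is far from private. This can be repaired at polynomial cost, which gives a function analogue of the private graph templates of \cite{DT}.

\begin{restatable}{theorem}{thmprivate}\label{thm:private}
For every $\alpha\in(0,1]$, conclusions (a)--(c) of Theorem~\ref{thm:main} can be achieved by an $\alpha$-differentially private algorithm that draws $\poly(m,1/\eta)/\alpha$ examples and makes $\poly(m,n,1/\eta,1/\alpha)$ steps and calls to $T$.
\end{restatable}

\subsection{Technical Overview}

The learner maintains a predictor $h$ and uses the tester as its critic.

\paragraph{Step 1: Uncertainty Is Rejected}
Suppose $h$ is noticeably uncertain about the labels. Then $\cB(h)$ has more entropy than a small class can hold, so it is far from the class and the tester rejects it. Since the tester accepts $f$, it distinguishes real labels from labels drawn according to $h$. This is where we use the full soundness of a tester, which must reject \emph{every} far function.

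\paragraph{Step 2: Betting on the Tester}
The usual hybrid argument converts this gap into a function that has correlation $\Omega(1/m)$ with $f-h$. Boosting with such functions takes $m^2$ rounds and $m^3$ examples. We instead treat acceptance by the tester as a bet that pays off on real labels. The fair value of the bet changes as the labels are revealed one at a time, and these changes define likelihood ratios. Reweighting $h$ by one of them, chosen at random, lowers the expected logarithmic loss by $\Omega(1/m)$. Hence $O(m)$ rounds and $O(m^2)$ examples suffice.

\paragraph{Step 3: Calibration}
When the tester stops objecting, $h$ is confident, but it might be confidently wrong. We therefore interleave calibration steps, which lower the same loss. A predictor that is both confident and calibrated is accurate, and its level sets form the partition.

\subsection{Related Work}

\paragraph{Learning and Refutation}
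The closest results turn \emph{refutation}, the task of distinguishing structured labels from uniformly random ones, into learning. Vadhan \cite{Vad} proved an equivalence for distribution-free PAC learning, and Kothari and Livni \cite{KL} proved one for agnostic learning under a fixed distribution. Both obtain a weak learner from Yao's hybrid argument \cite{Yao} and then boost it, by reweighting points or by relabeling them. Neither operation is available for realizable learning under a fixed distribution, and there refutation does not suffice: functions that vanish on half of the cube and are pseudorandom on the other half can be refuted but not learned. Theorem~\ref{thm:relaxed} identifies a decision problem that does suffice. For suitably closed circuit classes, natural proofs give learners that use membership queries \cite{CIKK}. Our reduction uses neither closure properties nor queries.

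\paragraph{Regularity and Outcome Indistinguishability}
Simulators that fool a given family of tests come from \cite{TTV}, and algorithms that learn them from \cite{HKRR,DKRRY}. We interleave calibration as in \cite{GHKRW}. Applying the hybrid argument to a tester to obtain templates is the idea of \cite{DT}. Our Lemma~\ref{lem:regularity} is a routine variant of the regularity lemmas for uniform algorithms in \cite{VZ13,HNOSS}. The link between distinguishing and logarithmic loss goes back to \cite{VZ12}, and the betting viewpoint to \cite{SV}. The quadratic count mirrors the one in correlation rounding \cite{BRS}.

\paragraph{Property Testing}
Sample-based testers were studied systematically in \cite{GR}, and their distribution-free sample complexity was compared with that of learning in \cite{BFH}. The running time of testers is the subject of \cite{FPR}. Carenini and Seth \cite{CS} recently proved a converse of a different kind for dense graphs: testing implies distance estimation with a polynomial loss in queries.

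\paragraph{Private Learning}
Our private algorithm uses private prediction \cite{DF} and the teacher--student method \cite{PAEGT,BTT}. That method is usually analyzed assuming that independently trained teachers agree. They need not agree here, so we train the teachers jointly. We rely on being able to sample unlabeled points. For unknown distributions, efficient learning does not imply efficient private learning, under cryptographic assumptions \cite{BZ}.

\subsection{Paper Organization}

Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:learn} proves Theorem~\ref{thm:main} and Proposition~\ref{prop:opt}. Section~\ref{sec:char} proves the three characterizations, and Section~\ref{sec:private} proves Theorem~\ref{thm:private}.

\section{Preliminaries}\label{sec:prelim}

Let $\cX=\{0,1\}^n$, and let $\cD$ be a distribution on $\cX$, uniform unless stated otherwise. Inner products, norms, and distances are taken under $\cD$. Classes are nonempty, and $f$ is \emph{$\eps$-far} from $\cC$ if $\dist(f,\cC)>\eps$. We write $[u]_a^b$ for the point of $[a,b]$ nearest to $u$. We allow coins of rational bias, since fair coins simulate them with exponentially small error. The coins on which privacy depends have dyadic bias and are exact.

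\paragraph{Predictors}
A \emph{predictor} is a function $h:\cX\to[0,1]$. A \emph{real example} is a pair $(x,f(x))$ with $x\sim\cD$. A \emph{modeled example} is a pair $(x,y)$ with $x\sim\cD$ and $y$ a fresh bit of mean $h(x)$. Coupling $\cB(h)$ and $\cB(h')$ pointwise shows that
\begin{equation}\label{eq:lip}
|\dist(h,\cC)-\dist(h',\cC)|\le\|h-h'\|_1 .
\end{equation}
When $1/\xi$ is an integer, the \emph{bins} of $h$ are the sets $B_j=\{x:\lfloor h(x)/\xi\rfloor=j\}$ for $0\le j\le1/\xi$. The \emph{calibration error} is $\calib_\xi(h)=\sum_j|\ip{\one_{B_j}}{f-h}|$.

\paragraph{Tests}
An \emph{$m$-sample test} $T(z_1,\dots,z_m;r)\in\{0,1\}$ takes $m$ labeled points and a random seed $r$. Let $p_T(h)$ be its acceptance probability on $m$ independent modeled examples. In particular, $p_T(f)$ is its acceptance probability on real examples. We assume that every tester begins by overwriting the label of each repeated point with the label of its first occurrence. This has no effect on real examples, and it ensures that
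\begin{equation}\label{eq:avg}
p_T(h)=\E_{g\sim\cB(h)}p_T(g).
\end{equation}
Testers err with probability at most $1/3$, which repetition can reduce. An efficient \emph{PAC learner} receives examples of some $f\in\cP_n$ and, with probability at least $9/10$, outputs a circuit within distance $\eps$ of $f$.

\begin{lemma}[Hybrid Identity]\label{lem:hybrid}
Draw a uniform $i\in[m]$, real examples $z_{<i}$, modeled examples $\tilde z_{>i}$, and a seed $r$. Let
\[
\phi(x)=T(z_{<i},(x,1),\tilde z_{>i};r)-T(z_{<i},(x,0),\tilde z_{>i};r).
\]
Then $\E\ip{\phi}{f-h}=(p_T(f)-p_T(h))/m$.
\end{lemma}
\begin{proof}
Given $i$, the expectation is the change in acceptance probability when example $i$ switches from modeled to real. These changes telescope.
\end{proof}

\paragraph{Concentration}
Besides Hoeffding's inequality we use three standard facts \cite{BLM}. If changing the $i$th of several independent inputs changes a function by at most $c_i$, then its variance is at most $\frac14\sum c_i^2$. A centered sum of independent variables with ranges of lengths $c_i$ is subgaussian with variance proxy $\frac14\sum c_i^2$. The expected maximum of $N$ centered subgaussian variables with proxy $\sigma^2$ is at most $\sqrt{2\sigma^2\ln N}$.

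\paragraph{Differential Privacy}
An algorithm is \emph{$\alpha$-differentially private} \cite{DMNS} if replacing one labeled example in its input changes the probability of every set of outputs by a factor of at most $e^\alpha$.

\section{Learning Structured Symmetry}\label{sec:learn}

In this section we prove Theorem~\ref{thm:main}. The three lemmas leading to it hold for any distribution $\cD$, provided that the algorithm can draw unlabeled points from $\cD$.

\subsection{Betting on the Tester}

Write $h(1\mid x)=h(x)$ and $h(0\mid x)=1-h(x)$. Our potential is the logarithmic loss
\[
\ell(h)=-\E_{x\sim\cD}\ln h(f(x)\mid x)\ge0 .
\]
Algorithm~\ref{alg:refine} lowers it using fewer than $m$ real examples. The modeled examples are drawn once and stored. Evaluating $h'(x)$ therefore takes one evaluation of $h(x)$ and $2m$ calls to $T$, and the cost of repeated refinement is additive.

\begin{algorithm}[ht]
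\caption{$\textsc{Refine}(h,T,\lambda)$, for an $m$-sample test $T$ and $\lambda\in(0,1]$}\label{alg:refine}
\begin{algorithmic}[1]
\State draw a uniform $i\in[m]$ and $i-1$ real examples $z_{<i}$
\For{$k=1,\dots,m$}
\State draw $m-i$ modeled examples $\tilde z^{\,k}_{>i}$ and a seed $r^k$
\EndFor
\State define $W(x,y)=1+\frac{\lambda}{m}\sum_{k=1}^mT(z_{<i},(x,y),\tilde z^{\,k}_{>i};r^k)$
\State define $Z(x)=h(0\mid x)W(x,0)+h(1\mid x)W(x,1)$
\State \Return the predictor $h'$ with $h'(y\mid x)=h(y\mid x)W(x,y)/Z(x)$
\end{algorithmic}
\end{algorithm}

\begin{lemma}[Refinement]\label{lem:refine}
If $\ell(h)<\infty$ and $p_T(f)-p_T(h)\ge\lambda$, then $h'=\textsc{Refine}(h,T,\lambda)$ satisfies
\[
\E[\ell(h)-\ell(h')]\ge\frac{3\lambda^2}{8m}.
\]
\end{lemma}

\begin{proof}
For $0\le i\le m$, define the value of the bet after $i$ examples:
\[
M_i(z_{\le i})=1+\lambda\Pr[T(z_{\le i},\tilde z_{>i};r)=1],
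\]
where the probability is over modeled examples $\tilde z_{>i}$ and the seed. Let $a_i=\E\ln M_i(z_{\le i})$, with $z_{\le i}$ real. The decrease in loss is
\[
\ell(h)-\ell(h')=\E_x\ln W(x,f(x))-\E_x\ln Z(x).
\]
We fix $i$ and $z_{<i}$ and bound the two terms separately.

For each $(x,y)$, the variable $W(x,y)\ge1$ has mean $\mu=M_i(z_{<i},(x,y))\ge1$ and variance at most $\lambda^2/(4m)$. Taylor's theorem gives $\ln w\ge\ln\mu+(w-\mu)/\mu-(w-\mu)^2/2$ for $w,\mu\ge1$. Hence
\[
\E\ln W(x,f(x))\ge\E_x\ln M_i(z_{<i},(x,f(x)))-\frac{\lambda^2}{8m}.
\]
Averaging $Z(x)$ over $x\sim\cD$ amounts to making example $i$ a modeled example. So the mean of $Z(x)$, over $x$ and the stored examples and seeds, is $M_{i-1}(z_{<i})$. By Jensen's inequality,
\[
\E\ln Z(x)\le\ln M_{i-1}(z_{<i}).
\]
Averaging over $z_{<i}$, the expected decrease given $i$ is at least $a_i-a_{i-1}-\lambda^2/(8m)$. Averaging over $i$, it is at least $(a_m-a_0-\lambda^2/8)/m$. Finally, the inequalities $u-u^2/2\le\ln(1+u)\le u$ give $a_m\ge\lambda p_T(f)-\lambda^2/2$ and $a_0\le\lambda p_T(h)$. Thus $a_m-a_0\ge\lambda^2/2$.
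\end{proof}

\subsection{Learning a Simulator}

We now refine until neither the test nor the calibration check objects. The set $S$ below is empty except in the proof of Theorem~\ref{thm:relaxed}.

\begin{lemma}[Simulator Learning]\label{lem:sim}
Let $T$ be an $m$-sample test, let $1/\gamma,1/\xi\ge2$ be integers, and suppose the values of $f$ on a set $S$ are known. There is an algorithm that draws $O(m^2/\gamma^2+\xi^{-5})$ real examples and makes $\poly(m,n,1/\gamma,1/\xi,|S|)$ steps, unlabeled draws, and calls to $T$. With probability at least $0.95$, it outputs a predictor $h$ that equals $f$ on $S$ and satisfies
\[
|p_T(h)-p_T(f)|\le\gamma,\qquad \calib_\xi(h)\le\xi .
\]
Evaluating $h$ takes polynomial time and $O(m^2/\gamma^2)$ calls to $T$.
\end{lemma}

\begin{proof}
Let $h$ initially equal $f$ on $S$ and $1/2$ elsewhere, so $\ell(h)\le\ln2$. Refinement keeps the loss finite and never changes a value $0$ or $1$. Compute an estimate $\hat p$ of $p_T(f)$ to within $\gamma/8$. Then repeat the following round, with fresh randomness throughout.

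\begin{enumerate}
\item Using modeled examples, compute an estimate $\hat q$ of $p_T(h)$ to within $\gamma/8$. If $\hat p-\hat q>\gamma/2$, replace $h$ by $\textsc{Refine}(h,T,\gamma/4)$. If $\hat q-\hat p>\gamma/2$, replace it by $\textsc{Refine}(h,1-T,\gamma/4)$. In either case, pay $3\gamma^2/(128m)$ and end the round.
\item Otherwise, use real examples to compute estimates $\hat\rho_j$ of $\rho_j=\ip{\one_{B_j}}{f-h}$ with $\sum_j|\hat\rho_j-\rho_j|\le\xi/4$. If $\sum_j|\hat\rho_j|\le3\xi/4$, output $h$.
\item Otherwise, put $c(x)=\one[\hat\rho_j>0]$ for $x\in B_j$, and let $C(x,y)=\one[y=c(x)]$, a one-sample test. Replace $h$ by $\textsc{Refine}(h,C,\xi/2)$ and pay $3\xi^2/32$.
\end{enumerate}
The algorithm aborts as soon as its total payment exceeds $50$.

\paragraph{Resources}
There are $O(m/\gamma^2)$ refinements in step 1, and steps 2 and 3 run $O(\xi^{-2})$ times. By Hoeffding's inequality, $O(m/\gamma^2)$ real examples make $\hat p$ accurate with probability $0.99$. Polynomially many modeled examples make all the estimates $\hat q$ accurate with probability $0.99$.

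In step 2, the total error $\sum_j|\hat\rho_j-\rho_j|$ is the largest of $2^{1+1/\xi}$ deviations of empirical means of $[-1,1]$-valued variables, one for each choice of signs. So $O(\xi^{-3})$ real examples per execution make all executions accurate with probability $0.99$. The total number of real examples is $O(m^2/\gamma^2+\xi^{-5})$.

To evaluate $h(x)$, replay the refinements in order. Each multiplies the odds at $x$ by a ratio of polynomially bounded integers. That ratio is determined by $2m$ calls to $T$, or by the current bin of $x$. This gives the remaining resource bounds.

\paragraph{Correctness}
Suppose the estimates made so far are accurate. Then an output satisfies both conclusions. Moreover, any refinement meets the hypothesis of Lemma~\ref{lem:refine}. In step 1 the true gap is at least $\gamma/4$, and in step 3
\[
p_C(f)-p_C(h)=\ip{2c-1}{f-h}\ge\sum_j|\hat\rho_j|-\xi/4\ge\xi/2 .
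\]
In both cases the expected decrease in loss is at least the payment.

Let $I_k$ indicate that round $k$ performs a refinement and that all estimates up to that point are accurate. Let $G_k$ be its payment and $\ell_k$ the loss after it. The indicator and the payment are determined before the refinement draws its randomness, so
\[
\E\sum_kI_kG_k\le\E\sum_kI_k(\ell_{k-1}-\ell_k)\le\ln2 .
\]
The last step holds because $I_k$ is nonincreasing, so the sum telescopes, and losses are nonnegative. By Markov's inequality, the probability of aborting with all estimates accurate is at most $(\ln2)/50<0.02$. The total failure probability is below $0.05$.
\end{proof}

\subsection{Constructing the Partition}

The soundness of the tester enters only in the next lemma.

\begin{lemma}[Rounding]\label{lem:round}
Let $T$ reject every function $\eps$-far from $\cC$ with probability at least $2/3$. Let $h$ satisfy $p_T(h)\ge1/2$ and $\calib_\xi(h)\le3\xi$, and put
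\[
\kappa=\sum_{x:\,0<h(x)<1}\cD(x)^2,\qquad v=\xi\lfloor h/\xi\rfloor,\qquad b=\one[v\ge1/2].
\]
If $\bar f$ is obtained by averaging $f$ on each bin of $h$, then
\[
\dist(\bar f,\cC)\le\eps+4\xi+\sqrt\kappa,\qquad
\Pr[b\ne f]\le\eps+5\xi+\sqrt{\kappa(2+\ln|\cC|)} .
\]
\end{lemma}

\begin{proof}
Let $g\sim\cB(h)$ and $a=\Pr[\dist(g,\cC)\le\eps]$. By \eqref{eq:avg}, we have $1/2\le a+(1-a)/3$, so $a\ge1/4$. Flipping $g(x)$ changes $\dist(g,\cC)$ by at most $\cD(x)$, so this distance has variance at most $\kappa/4$. Chebyshev's inequality now gives
\begin{equation}\label{eq:close}
\dist(h,\cC)\le\eps+\sqrt\kappa .
\end{equation}
Let $\bar h$ be obtained by averaging $h$ on each bin. Then $\|\bar f-\bar h\|_1=\calib_\xi(h)\le3\xi$. On each bin, $h$, $\bar h$, and $v$ lie in a common interval of length $\xi$. Hence $\|\bar f-h\|_1$ and $\|\bar f-v\|_1$ are at most $4\xi$. The first claim follows from \eqref{eq:lip} and \eqref{eq:close}.

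For the second, let $u(h)=\E_x\min\{h(x),1-h(x)\}$. For each $c\in\cC$, the variable $\dist(g,c)$ has mean at least $u(h)$ and is subgaussian with proxy $\kappa/4$. The maximal inequality gives
\[
\dist(h,\cC)=\E\min_{c\in\cC}\dist(g,c)\ge u(h)-\sqrt{\kappa\ln|\cC|/2}.
\]
With \eqref{eq:close} and $(1+w)^2\le2+2w^2$, this yields $u(h)\le\eps+\sqrt{\kappa(2+\ln|\cC|)}$. Since $b$ is Boolean and constant on bins,
\[
\Pr[b\ne f]=\|b-\bar f\|_1\le\|b-v\|_1+4\xi=u(v)+4\xi\le u(h)+5\xi .\qedhere
\]
\end{proof}

\thmmain*

\begin{proof}
Apply Lemma~\ref{lem:sim} with $S=\varnothing$, $\gamma=1/6$, and $\xi=1/\lceil5/\eta\rceil$. When it succeeds, $p_T(h)\ge1/2$. Let $\pi$ be the partition into the bins of $h$. Since $\kappa\le2^{-n}$, Lemma~\ref{lem:round} gives (a) and (b).

For (c), let $g\sim\cB(\bar f)$. Its Shannon entropy is $\sum_xH_2(\bar f(x))=2^nH(f(x)\mid\pi(x))$. Write $g=c\oplus e$, where $c$ is a nearest member of $\cC$. By (b), the average over $x$ of $\Pr[e(x)=1]$ is at most $\delta\le1/2$. Subadditivity of entropy and concavity of $H_2$ give
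\[
H(g)\le H(c)+\sum_xH(e(x))\le\log_2|\cC|+2^nH_2(\delta).\qedhere
\]
\end{proof}

\subsection{Optimality}

The example in part (i) is the familiar collision tester, as in \cite{KR}.

\propopt*

\begin{proof}
For (i), take the functions of the first $\log_2d$ bits. Reject if two examples have the same prefix and different labels. Members of the class are never rejected.

Suppose $f$ is $\eps$-far, and let $q_a$ be its mean on the points with prefix $a$. A given pair of examples causes rejection with probability
\[
\beta=d^{-2}\sum_a2q_a(1-q_a)\ge d^{-2}\sum_a\min\{q_a,1-q_a\}\ge\eps/d .
\]
Two pairs that share one example both do so with probability at most $\beta/d$. The number $Y$ of such pairs therefore has mean $\binom m2\beta$ and variance at most $\E Y+m^3\beta/d$. By Chebyshev's inequality, $\Pr[Y=0]=O(d/(\eps m^2)+1/(\eps m))$. So $m=O(\sqrt d)$ suffices for $\eps=1/10$.

On the other hand, given at most $d/10$ examples of a uniformly random member, any learner has expected error at least $0.45$. Error $1/5$ with probability $9/10$ would make the expected error at most $0.28$.

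For (ii), condition on the sample points and the algorithm's coins, which are independent of $f$. The $N$ labels determine $\pi$. The numbers of ones of $f$ in the parts take at most $k(n+1)$ bits to specify. Given these numbers, there are at most $2^{2^nH(f(x)\mid\pi(x))}$ possibilities for $f$. Thus $\log_2|\cC|=H(f)\le N+k(n+1)+2^n\E H(f(x)\mid\pi(x))$.
\end{proof}

\section{Characterizing Efficient Testability}\label{sec:char}

We first treat learnable and sparse classes, and then arbitrary properties. Throughout, a learner run outside its promise is stopped at its time bound.

\subsection{Testing and PAC Learning}

\thmrelaxed*

\begin{proof}
Given a learner, run it with accuracy $\eps/2$ and estimate the error of its hypothesis to within $\eps/5$. Accept if the estimate is at most $3\eps/4$. This is a tester of the required kind, with $q$ bounding the size of the hypothesis.

Conversely, let $T$ be the tester with proximity $\eps/3$. Let $\cC$ be the class of circuits of size $q(3n/\eps)$, and let $L=\poly(n/\eps)$ be an upper bound on $2+\ln|\cC|$. Unlabeled points are available by discarding labels. The only new difficulty is that $\cD$ may have heavy points, and we handle them by memorization.

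Draw $N=\lceil900L/\eps^2\rceil$ examples and let $S$ be their set of points. Since $w(1-w)^N\le1/N$ on $[0,1]$,
\[
\E\sum_{x\notin S}\cD(x)^2=\sum_x\cD(x)^2(1-\cD(x))^N\le1/N .
\]
So the sum is at most $\eps^2/(9L)$ with probability at least $0.99$. Apply Lemma~\ref{lem:sim} with this $S$, with $\gamma=1/6$, and with $\xi=1/\lceil15/\eps\rceil$. Its output is Boolean on $S$, so Lemma~\ref{lem:round} applies with $\kappa\le\eps^2/(9L)$. The resulting hypothesis has error at most $\eps/3+\eps/3+\eps/3$, with probability at least $0.94$.
\end{proof}

The next two proofs use the following observation. If an $m$-sample tester $T$ errs with probability at most $\beta$, then every Boolean $g$ satisfies
\begin{equation}\label{eq:tolerance}
p_T(g)\ge1-\beta-m\cdot\dist(g,\cP),
\end{equation}
because $g$ and its nearest member of $\cP$ disagree on the sample with probability at most $m\cdot\dist(g,\cP)$. Taking $\beta=1/10$ shows that \emph{every efficiently sample-testable property is efficiently query-testable}, with tolerance $1/(10m)$.

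\thmsparse*

\begin{proof}
Suppose $\cP$ is efficiently testable from samples. It remains to learn it with error $\eps$. If $(2+\ln|\cP_n|)/2^n\le\eps^2/9$, apply Theorem~\ref{thm:main} with $\cC=\cP_n$, proximity $\eps/3$, and $\eta=\eps/3$. Otherwise, sparsity gives $2^n\le\poly(1/\eps)$, and $O(n2^n)$ examples reveal all of $f$.

Conversely, let $\tau\le\eps/4$ be an inverse-polynomial tolerance of the query tester with proximity $\eps/2$. Run the learner with accuracy $\tau$ to get a hypothesis $b$. Use fresh examples to distinguish $\dist(b,f)\le\eps/4$ from $\dist(b,f)>\eps/2$, and run the query tester on $b$. Amplify both checks to error $1/20$, and accept if both pass. If $f\in\cP$, we accept with probability at least $0.8$. If $f$ is $\eps$-far, then $b$ is $\eps/2$-far from $f$ or from $\cP$, and the corresponding check rejects with probability at least $0.95$.
\end{proof}

\subsection{Regularity Templates for Learners}

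The templates of \cite{DT} must fool all small circuits, and this cannot be checked efficiently if one-way functions exist. Indeed, for a large enough polynomial $s$, a random function is indistinguishable from the constant $1/2$ by circuits of size $s$, whereas a pseudorandom function is far from having that property. Restricting to auditors, which must \emph{find} their distinguishers, removes the obstacle.

\begin{lemma}[Efficient Regularity]\label{lem:regularity}
Given $t$ and examples of any $f$, one can compute in time $\poly(n,t)$, with probability at least $9/10$, a circuit for a $t$-regular template for $f$.
\end{lemma}

\begin{proof}
Start with $h=1/2$, and let $\theta$ be the power of two in $(1/(8t),1/(4t)]$. There are fewer than $2t$ auditors. In each round, estimate $\E[A(x)(f(x)-h(x))]$ for each of them to within $1/(4t)$. If all the estimates are at most $3/(4t)$ in absolute value, output $h$.

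Otherwise, choose an auditor whose estimate is larger, and let $\sigma$ be the sign of that estimate. Fix fresh examples and coins for this auditor. This gives a function $\phi:\cX\to\{-1,0,1\}$ with a circuit of size $\poly(n,t)$. Replace $h$ by $[h+\theta\sigma\phi]_0^1$. Abort after $100t^2$ such updates.

By Hoeffding's inequality, polynomially many examples make all estimates accurate with probability $0.95$. When they are accurate, an output is $t$-regular, and an update has $\E\sigma\ip{\phi}{f-h}\ge1/(2t)$. Clipping does not increase the distance to $f$, so the update lowers $\|f-h\|_2^2$ in expectation by at least
\[
\theta/t-\theta^2\ge3/(32t^2).
\]
This potential starts at $1/4$. By the stopping argument in Lemma~\ref{lem:sim}, the probability of aborting with all estimates accurate is at most $(8t^2/3)/(100t^2)<0.03$. The values of $h$ are multiples of $\theta$, and each update adds $\poly(n,t)$ gates.
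\end{proof}

\thmgeneral*

\begin{proof}
We prove the two directions separately.

\paragraph{Testability Implies Reducibility}
Query-testability was shown above. Fix $\eps$, and let $2^{-j}\in(\eps/4,\eps/2]$. Let $T$ be the tester with proximity $2^{-j}$, amplified to error at most $2^{-j}/8\le\eps/16$. We may assume that its sample size $m=\poly(n/\eps)$ is a power of two. Every Boolean $g$ satisfies
\begin{equation}\label{eq:two}
p_T(g)\ge1-\frac{\eps}{16}-m\cdot\dist(g,\cP),\qquad
\dist(g,\cP)\le\frac\eps2+\frac\eps{16}+1-p_T(g).
\end{equation}
The first inequality is \eqref{eq:tolerance}. The second is trivial if $\dist(g,\cP)\le\eps/2$, and otherwise it follows from $p_T(g)\le\eps/16$. By \eqref{eq:avg}, both inequalities extend to predictors.

Computing $\phi(x)$ as in Lemma~\ref{lem:hybrid} takes time $\poly(n/\eps)$, and the program for it consists of fixed code and the number $j$. So it is a $t$-auditor for all $t\ge q(n/\eps)$, if $q$ is a large enough polynomial. Enlarge $q$ so that $q(n/\eps)\ge16m/\eps$. Every $t$-regular template $h$ for $f$ then satisfies
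\[
|p_T(f)-p_T(h)|\le m/t\le\eps/16 .
\]
Suppose one of $f$ and $h$ has distance at most $1/q(n/\eps)$ from $\cP$. By \eqref{eq:two}, it is accepted with probability at least $1-\eps/8$. So both are accepted with probability at least $1-3\eps/16$. By \eqref{eq:two} again, both have distance at most $3\eps/4$.

\paragraph{Reducibility Implies Testability}
Let $q\ge2$ be as in Definition~\ref{def:reducible}, and put $\rho=1/q(n/\eps)$ and $R=\lceil6/\rho\rceil$. Let $Q$ be the query tester with proximity $\rho/2$, amplified to error $1/(20R)$, and let $\tau$ be its tolerance. Put $\eps^*=\tau/(20R)$, and take an integer $t=\poly(n/\eps)$ that is at least both $q(n/\eps)$ and $q(n/\eps^*)$.

Our tester computes a template $h$ by Lemma~\ref{lem:regularity}. It then runs $Q$ on $R$ independent functions $g\sim\cB(h)$, sampling their values as needed, and accepts if all the runs accept. This takes time $\poly(n/\eps)$. Except with probability $0.15$, the template is $t$-regular and no run of $Q$ errs.

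Suppose $h$ is $t$-regular. If $f\in\cP$, then $\dist(h,\cP)\le\eps^*$. By Markov's inequality, all $R$ functions are within $\tau$ of $\cP$ except with probability $0.05$. If $f$ is $\eps$-far, then $\dist(h,\cP)>\rho$, so each function is $\rho/2$-far with probability at least $\rho/2$. At least one is $\rho/2$-far except with probability $e^{-3}<0.05$. In both cases the tester is correct with probability at least $0.8$.
\end{proof}

\section{Private Learning}\label{sec:private}

We privately generate synthetic examples that serve the learner as well as real ones do, and then run the learner on them. To express ``as well,'' consider a test $U$ that takes $M$ \emph{training} examples and $M$ \emph{validation} examples. Let $P(h)$ be its acceptance probability when the training examples are modeled by $h$ and the validation examples are real.

\begin{lemma}[Private Synthetic Examples]\label{lem:synthetic}
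For all $\alpha,\beta\in(0,1]$, there is an $\alpha$-differentially private algorithm that draws $O(M^6/(\beta^4\alpha))$ real examples, makes $\poly(M,n,1/\beta,1/\alpha)$ steps and calls to $U$, and outputs $M$ labeled points. Given these points for training and fresh real examples for validation, $U$ accepts with probability at least $P(f)-\beta$.
\end{lemma}

\begin{proof}
Let $\theta$ be the largest power of two that is at most $\beta/(2M)$, and put $J=\theta^{-2}$. Let $K$ be the smallest power of two that is at least $2JM/\alpha$. Split the input into $JK$ blocks of $2M$ examples, indexed by $(j,k)\in[J]\times[K]$. Start with $h_1=1/2$, and do the following for $j=1,\dots,J$.

Draw a list $\tilde z^{\,j}$ of $M$ examples modeled by $h_j$, at fresh uniform points. For each $k$, form a function $\phi_{jk}$ as in Lemma~\ref{lem:hybrid} for the test $U$. Its modeled examples come from $\tilde z^{\,j}$, and its real training and validation examples come from block $(j,k)$. Set
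\[
\phi_j=\frac1K\sum_k\phi_{jk},\qquad h_{j+1}=[h_j+\theta\phi_j]_\theta^{1-\theta}.
\]
Finally, output $\tilde z^{\,j}$ for a uniformly random $j\in[J]$.

\paragraph{Privacy Analysis}
Fix the fresh points, the hybrid indices, the seeds, and the final index, none of which depends on the input. It suffices to show that the sequence of all $JM$ modeled labels is private.

Fix a value of this sequence. Each $\phi_{jk}$ is then a function of block $(j,k)$ alone. Replacing one input example therefore changes just one $\phi_j$, by at most $2/K$ at each point. Clipping is $1$-Lipschitz, so every predictor changes by at most $2\theta/K$ at each point. The conditional probability of each label is at least $\theta$, so it changes by a factor of at most $1+2/K$. The probability of the whole sequence changes by a factor of at most $e^{2JM/K}\le e^\alpha$.

\paragraph{Utility Analysis}
We use the usual analysis of online gradient descent \cite{Zin}. Let $f^*=[f]_\theta^{1-\theta}$. Then
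\[
\|h_{j+1}-f^*\|_2^2\le\|h_j-f^*\|_2^2-2\theta\ip{\phi_j}{f^*-h_j}+\theta^2 .
\]
Sum over $j$, and use $\|h_1-f^*\|_2^2\le1/4$ and $|f-f^*|\le\theta$. This gives
\[
\frac1J\sum_j\ip{\phi_j}{f-h_j}\le\frac{1/4+J\theta^2}{2\theta J}+\theta\le2\theta .
\]
Apply Lemma~\ref{lem:hybrid}, regarding the validation examples as part of the seed. Given $h_j$, the $j$th inner product has expectation $(P(f)-P(h_j))/M$. Hence $\frac1J\sum_j\E P(h_j)\ge P(f)-2M\theta\ge P(f)-\beta$. The left side is the probability that $U$ accepts the output.
\end{proof}

\thmprivate*

\begin{proof}
Put $\gamma=1/18$ and $\xi=1/\lceil5/\eta\rceil$, and define a test $U$ as follows. It runs the algorithm of Lemma~\ref{lem:sim} on its training examples, and rejects if that algorithm aborts. Otherwise it obtains a predictor $h$. Using its validation examples and examples modeled by $h$, it estimates $|p_T(h)-p_T(f)|$ to within $\gamma$ and $\calib_\xi(h)$ to within $\xi$. It accepts if the estimates are at most $2\gamma$ and $2\xi$, respectively. For some $M=\poly(m,1/\eta)$, both estimates are accurate with probability at least $0.99$, whatever $h$ is. Thus $P(f)\ge0.94$.

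Apply Lemma~\ref{lem:synthetic} with $\beta=0.01$, and run the algorithm of Lemma~\ref{lem:sim} on the synthetic examples. This is post-processing, so the result is $\alpha$-differentially private. With probability at least $0.92$, the test $U$ would accept the resulting $h$ on the basis of accurate estimates. In that event,
\[
p_T(h)\ge p_T(f)-3\gamma\ge1/2,\qquad \calib_\xi(h)\le3\xi .
\]
Lemma~\ref{lem:round} now gives (a) and (b), and (c) follows from (b) as before.
\end{proof}

\end{document}
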